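\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareFontEncoding{OT2}{}{}
\newcommand{\Sha}{{\mbox{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont Sh}}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\CH}{\mathrm{CH}_0}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rk}{rk}

\title{The period-index problem and zero-cycles on torsors under abelian varieties}
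\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a sufficiently general abelian variety of any dimension over a number field, and assume that its Shafarevich-Tate groups over finite extensions are finite. We determine the index of every torsor under $A$. In particular, period equals index for locally trivial torsors. We also prove Colliot-Th\'el\`ene's conjecture for these torsors: the Brauer-Manin obstruction controls the existence of zero-cycles of each degree, and weak approximation for them. The genericity hypotheses hold for $100\%$ of products of Jacobians of odd degree hyperelliptic curves of given genera, and the conjecture follows for the products of the curves too. The proof uses a first and a second descent in families of dihedral twists.
\end{abstract}

\maketitle

\section{Introduction}

We solve the period-index problem over number fields for torsors under sufficiently general abelian varieties, assuming that Shafarevich-Tate groups are finite.

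Let $X$ be a torsor under an abelian variety $A$ over a number field $k$. Its period $P$ is the order of $[X]\in H^1(k,A)$, and its index $I$ is the least positive degree of a zero-cycle on $X$. Let $X^{(d)}$ be the torsor of class $d[X]$. Then $X^\bullet=\coprod_d X^{(d)}$ is an extension of $\Z$ by $A$, and summing points defines the Albanese map
\[\alb:\CH(X)\to X^\bullet(k).\]
We write $T(X)$ for its kernel, $X_v$ for $X\times_k k_v$, and $I_v$ for the index of $X_v$.

For a prime $\ell$, call $A$ \textbf{$\ell$-typical} if the following hold.
\begin{itemize}
\item[(T1)] $A=A_1\times\dots\times A_r$, where $A_i$ has dimension $g_i\geq1$ and a principal polarization given by a symmetric line bundle over $k$.
\item[(T2)] For each $i$ there is a finite place $v_i\nmid2$ at which $A_i$ has semistable reduction of toric rank one and the other factors have good reduction.
\item[(T3)] The image of $G_{k(\mu_\ell)}$ on $A[\ell]$ is $\prod_i\Gamma_i$. Here $\Gamma_i=\Sp(A_i[\ell])$ if $\ell$ is odd. If $\ell=2$, then $\Gamma_i$ is the symmetric group $S_{2g_i+1}$, acting on the vectors of sum zero in $\F_2^{2g_i+1}$.
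\end{itemize}
Our results are conditional on the hypothesis
\begin{itemize}
\item[(F)] $\Sha(A/K)$ is finite for every finite extension $K/k$.
\end{itemize}

\begin{thm}\label{index}
Assume {\rm(F)}, and let $A$ be $\ell$-typical for every prime $\ell\mid P$.
\begin{itemize}
\item[(a)] $I$ is the least $d>0$ such that some point of $X^{(d)}(k)$ lies in $\alb(\CH(X_v))$ for all $v$. In particular $I$ divides $P\cdot\operatorname{lcm}_v I_v$.
\item[(b)] If $[X]\in\Sha(A/k)$, then $I=P$.
\item[(c)] Let $[X]\in\Sha(A/k)$. If $P$ is even, suppose that the geometric component group of each $A_i$ at $v_i$ has odd order. Then $X$ has a point over an extension of degree $P$ with solvable Galois closure.
\end{itemize}
\end{thm}

For elliptic curves, (b) is a theorem of Cassels \cite{Cassels}, and (a) is the criterion given by O'Neil's period-index obstruction \cite{ONeil}. Clark \cite{Clark1} and Clark and Sharif \cite{CS} used that criterion to construct torsors with $I=P^2$. In dimension $g$ one has $P\mid I\mid P^{2g}$ \cite{LT}, and the improvements in \cite{Clark2} also grow with $g$. By \cite{LT}, $I_v\mid P$ at places $v\nmid P$ of good reduction. So if $X$ has points at the remaining places, (a) gives $I\mid P^2$ in every dimension.

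Behind the period-index problem lies the conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito that the Brauer group governs zero-cycles on every smooth projective variety \cite{CT,Wit}. We prove it for our torsors in the following form.

\begin{thm}\label{BM}
Assume {\rm(F)}, and let $A$ be $\ell$-typical for all $\ell$. Let $X$ be a torsor under $A$, and let $(z_v)$ be a family of zero-cycles of degree $d$ on the $X_v$ which is orthogonal to $\Br(X)$. Then for every finite set $S$ of places and every $n\geq1$ there is a zero-cycle $z$ of degree $d$ on $X$ with $z=z_v$ in $\CH(X_v)/n$ for all $v\in S$.
\end{thm}

\begin{cor}\label{most}
Fix $g_1,\dots,g_r\geq2$, and order the tuples of monic polynomials $f_i\in\mathcal O_k[x]$ of degrees $2g_i+1$ by the size of their coefficients. For a set of tuples of density one, the product $A$ of the Jacobians of the curves $C_i:y^2=f_i(x)$ is $\ell$-typical for all $\ell$, with trivial component groups at the $v_i$. If such an $A$ satisfies {\rm(F)}, then Theorems \ref{index} and \ref{BM} apply to all torsors under $A$, and the conclusion of Theorem \ref{BM} also holds for $C_1\times\dots\times C_r$.
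\end{cor}

For curves the conjecture is a theorem of Saito \cite{Saito}, also under a finiteness hypothesis on $\Sha$. Most other known cases concern rationally connected varieties and fibrations in them; see \cite{HW}. For torsors under abelian varieties, Manin's theorem settles the existence of cycles of degree one, but it says nothing about $T(X)$. Gazaki and Koutsianas \cite{GK} and Wills \cite{Wills} have partial results on $T(X)$ for products of elliptic curves. Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CTSS} treat the existence of cycles of degree one on certain surfaces $y^2=f_1(x_1)f_2(x_2)$. As far as we know, the conclusion of Theorem \ref{BM} was not previously known, even under (F), for any geometrically simple abelian variety of dimension at least two.

Except for Theorem \ref{index}(c), these results follow from a local-global principle for the Albanese map. A subscript $(\ell)$ denotes tensor product with $\Z_{(\ell)}$.

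\begin{thm}\label{LG}
Let $A$ be $\ell$-typical and assume {\rm(F)}. Let $X$ be a torsor under $A$, let $S$ be a finite set of places containing those where $X$ has no point, and let $n$ be a power of $\ell$. Suppose that $a\in X^\bullet(k)_{(\ell)}$, and that $z_v\in\CH(X_v)_{(\ell)}$ satisfies $\alb(z_v)=a$ for each $v\in S$. Then there is $z\in\CH(X)_{(\ell)}$ with $\alb(z)=a$ and $z\equiv z_v\pmod n$ for all $v\in S$.
\end{thm}

The arithmetic input is Theorem \ref{split}, which produces points of degree $\ell$ on $X$ with prescribed trace and local behavior. For $\ell=2$ its existence part is Swinnerton-Dyer's method for Kummer varieties, as developed in \cite{SSD,HS}; those papers contain the case $P=2$ of Theorem \ref{index}(b) under similar hypotheses. For odd $\ell$ we replace quadratic twists by dihedral ones and use the parity results of Mazur and Rubin \cite{MR}. \c{C}iperiani and Wiles \cite{CW} earlier used anticyclotomic extensions to split genus one curves. Our second descent adapts the variation of the Cassels-Tate pairing studied by Harpaz \cite{Harpaz} and Morgan \cite{Morgan2}. We use it to control the local position of a point.

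Section 2 contains the deductions from Theorem \ref{LG}. Section 3 proves Theorem \ref{split} and Theorem \ref{index}(c). Section 4 collects the facts we need about zero-cycles, and Section 5 proves Theorem \ref{LG}. Section 6 discusses the hypotheses.

\section{Consequences of Theorem \ref{LG}}

Over a field where $X$ has a point, $\alb$ is surjective. Taking traces, we see that over any field the index of $X$ kills the cokernel of $\alb$.

\subsection{Theorem \ref{index}(a) and (b)}
Let $a\in X^\bullet(k)$ lie in $\alb(\CH(X_v))$ for all $v$. Then $a\in\alb(\CH(X))_{(\ell)}$ for every $\ell$, by Theorem \ref{LG} if $\ell\mid P$ and by the remark above otherwise. So $a\in\alb(\CH(X))$, which gives the formula for $I$. If $a\in X^{(P)}(k)$, then $(\operatorname{lcm}_vI_v)\,a$ satisfies the local conditions. This gives the bound, and also (b).

\subsection{Theorem \ref{BM}}
Put $W=X^{(d)}$. We claim that the adelic point $(\alb z_v)$ of $W$ is orthogonal to every $\alpha\in\Br(W)$ coming from a class $\xi\in H^1(k,A^\vee)$.

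Since $H^3(k,\mathbb G_m)=0$, the class $\xi$ also gives some $\beta\in\Br(X)$. Choose a finite set $S_1$ outside which $X$ has local points and $\alpha,\beta$ evaluate to zero. After adding a global cycle to all the $z_v$ and translating $W$ accordingly, we may assume that $z_v$ is effective for $v\in S_1$. By weak approximation there is an \'etale $k$-algebra $E$ such that these $z_v$ come from points of $(\Res_{E/k}X)(k_v)$. Complete them to an adelic point.

On $\Res_{E/k}X$, the pullback of $\alpha$ under the trace map and the corestriction of $\beta$ have the same image in $H^1(k,\Pic)$. They therefore differ by an element of $\Br(k)$. Hence $\sum\inv_v\alpha(\alb z_v)=\sum\inv_v\beta(z_v)=0$, as claimed.

Enlarge $S$ to contain the places where $X$ has no point. By (F) and Manin's theorem \cite[Theorem 6.2.3, Proposition 6.2.4]{Sk}, there is $a\in W(k)$ with $a-\alb z_v\in nI\cdot A(k_v)$ for $v\in S$. After changing $z_v$ by $n$ times a cycle, we have $\alb z_v=a$. As above, $a=\alb z_0$ for some $z_0\in\CH(X)$. By Theorem \ref{LG} and the Chinese remainder theorem, we can correct $z_0$ by an element of $T(X)$ so that it agrees with each $z_v$ modulo $n$. \qed

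\subsection{Corollary \ref{most}}
The Weierstrass point at infinity gives (T1). For a set of density one, each $f_i$ has Galois group $S_{2g_i+1}$, by Hilbert's irreducibility theorem. The geometric monodromy group of the family contains the principal congruence subgroup of level $2$ \cite{AC}. So by \cite[Theorem 1.1]{LSTX}, for a set of density one the image of Galois on $A_i[\ell]$ contains $\Sp(A_i[\ell])$ for all odd $\ell$.

Consider the condition that the discriminant of $f_i$ has valuation one at $v$, while the other discriminants are units. Its density is asymptotic to $1/Nv$, and these conditions are independent for different $v$. So for a set of density one, the condition holds for each $i$ at two places of different odd residue characteristics. At such a place $A_i$ has toric rank one and trivial component group, which gives (T2). If the place does not divide $\ell$, inertia acts by transvections on $A_i[\ell]$ and trivially on the other factors. The conjugates of these transvections generate $\Gamma_i$, which gives (T3).

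Let $\iota:C=\prod C_i\to A$ be the embedding given by the points at infinity. Choose a divisor $D_i$ on $A_i\times C_i$ whose fiber over $\alpha$ has class $\alpha+\infty$. The product of the $D_i$ defines $\rho:\CH(A)\to\CH(C)$, compatibly with field extensions. The pullback of $D_i$ to $C_i\times C_i$ is equivalent to the diagonal plus a divisor not dominating the first factor. So $\rho\iota_*$ is the identity. Now apply Theorem \ref{BM} to $(\iota_*z_v)$, and then apply $\rho$. \qed

\section{On splitting fields of prime degree}

From now on $\ell$ is fixed, $A$ is $\ell$-typical, and (F) holds. Put $M_i=A_i[\ell]$ and $M=\bigoplus M_i$. We call $v_1,\dots,v_r$ the \textbf{marked} places. A finite extension of $k$ is \textbf{admissible} if it is linearly disjoint from $k(M)$. Over such an extension $A$ is still $\ell$-typical, and we may mark any one place above each $v_i$.

\subsection{The splitting theorem}
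Let $L\supseteq k$ be a field and $a\in X^{(\ell)}(L)$. A \textbf{splitting} of $a$ is a pair $(F,x)$, where $F$ is an \'etale $L$-algebra of degree $\ell$ and $x\in X(F)$ has trace $a$. It defines a class $[x]\in\CH(X_L)$ with $\alb[x]=a$.

The splitting is \textbf{diagonal} if $x\in X(L)$. It is \textbf{cyclic} if $F$ is $L^\ell$ or a cyclic field extension. In that case $\sigma$ denotes a cyclic shift or a generator of the Galois group, and $A(F)^0$ denotes the group of points of trace zero. If $X(L)\neq\emptyset$, every $a$ has a splitting over $L^\ell$.

The solutions of $\ell x_0=a$ form a torsor under $M$, with class $s=(s_i)\in H^1(L,M)$. Every class arises from some pair $(X,a)$. We call $a$ \textbf{nondegenerate} if every $s_i$ is nonzero.

\begin{thm}\label{split}
Let $a\in X^{(\ell)}(k)$ be nondegenerate, and suppose that $X$ has a point at each marked place. Let $S$ be a finite set containing the marked places and the places where $X$ has no point. Suppose given a cyclic splitting $(F_v,x_v)$ of $a$ at each unmarked $v\in S$. If $\ell=2$, suppose also given two splittings at each marked place $v$, one over $k_v^2$ and one over the unramified quadratic extension.

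Then there are an extension $k'/k$, quadratic if $\ell$ is odd and trivial if $\ell=2$, and a splitting $(F,x)$ of $a$ over $k$ which becomes cyclic over $k'$, with the following properties.
\begin{itemize}
\item[(i)] Each unmarked $v\in S$ splits in $k'$, and under some isomorphism $F\otimes k_v\cong F_v$ we have $x-x_v\in(\sigma-1)A(F_v)^0$.
\item[(ii)] Let $v$ be marked. If $\ell=2$, then {\rm(i)} holds for one of the two given splittings. If $\ell$ is odd, then $k'\otimes k_v$ is the unramified quadratic extension of $k_v$, and it splits $F$.
\end{itemize}
\end{thm}

\subsection{Dihedral twists}
Let $\eta:G_k\to\{\pm1\}$ be the character of $k'$, and let $\Phi$ be $\F_\ell$ with $G_k$ acting through $\eta$. A cocycle $\chi\in Z^1(G_k,\Phi)$ makes $G_k$ act on the set $\F_\ell$ by $j\mapsto\eta(g)j+\chi(g)$. This defines an \'etale algebra $F_\chi$ of degree $\ell$, which is cyclic over $k'$.

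Let $\zeta$ be a primitive $\ell$th root of unity, and put $R=\Z[\zeta]$ and $\lambda=\zeta-1$. Let $g$ act on $R$ by $\zeta^j\mapsto\zeta^{\eta(g)j+\chi(g)}$, and form the twists
\[B_m=A\otimes\lambda^mR\qquad(m=0,1,2).\]
Thus $B_0=(\Res_{F_\chi/k}A)/A$, and $B_1$ is the trace zero subvariety of $\Res_{F_\chi/k}A$. Their Shafarevich-Tate groups are finite by (F). Over $k'$ they carry an action of $R$.

The isogenies $B_2\to B_1\to B_0$ have kernels $M\otimes\Phi$ and $M$. We have $B_0=B_1^\vee$, and $\varphi:B_1\to B_0$ is the induced polarization. Its pairing on $M$ is a nonzero multiple of the Weil pairing. Put $\mu=\zeta-\zeta^{-1}$ if $\ell$ is odd, and $\mu=2$ otherwise. Multiplication by $\mu$ identifies $B_2\to B_1$ with the twist of $\varphi$ by $\eta$.

All this makes sense over $k_v$, for a local class $\chi_v$. Let
\[L_v^+\subseteq H^1(k_v,M),\qquad L_v^-\subseteq H^1(k_v,M\otimes\Phi)\]
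be the Kummer images of $B_0(k_v)$ and $B_1(k_v)$ for the two isogenies. They are direct sums over $i$, and they have the following properties.

\begin{itemize}
\item[(L1)] Each is its own annihilator, by Tate duality. They coincide if $v$ splits in $k'$. If $\chi_v=0$, they are the usual Kummer images for $A$ and its twist $A^\eta$.
\item[(L2)] Fix $x_0\in X(\bar k)$ with $\ell x_0=a$, and put $s(g)=gx_0-x_0$. The map $x\mapsto y=x_0-x$ identifies the splittings of $a$ over $F_\chi$ with the solutions $y\in B_1(\bar k)$ of
\begin{equation}\label{y}
gy-y=s(g)\qquad(g\in G_k).
\end{equation}
The same holds locally. So $s_v\in L_v^+$ if and only if $a$ has a splitting over $F_{\chi_v}$.
\item[(L3)] Let $v\nmid\ell$ be a place of good reduction, unramified in $k'$. If $\chi_v$ is unramified, $L_v^\pm$ is the group of unramified classes. If $v$ splits in $k'$ and $\chi_v$ is ramified, $L_v^\pm$ contains no nonzero unramified class. Indeed, a trace from a totally ramified extension of degree $\ell$ lies in $\ell A(k_v)$.
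\end{itemize}

Let $\Sigma$ be a finite set containing the infinite places, the places above $\ell$, and the places where $A$ has bad reduction or $k'$ ramifies. A family $(\chi_v)_{v\in\Sigma}$ defines Selmer groups
\[\Sel_i^+\subseteq H^1(k,M_i),\qquad\Sel_i^-\subseteq H^1(k,M_i\otimes\Phi),\]
consisting of the classes which lie in $L_v^\pm$ for $v\in\Sigma$ and are unramified elsewhere. For $\ell=2$ the two groups are equal.

\subsection{Parity and auxiliary primes}
By (T1), $G_k$ preserves a quadratic form on $A_i[2]$. So $\Delta_i(g)=\dim A_i[2]^g\bmod2$ is a character, the Dickson invariant. When $\ell=2$ it is the sign character of $\Gamma_i$.

\begin{lemma}\label{parity}
Let $S$ be a finite set containing the places above $2$ and $\infty$ and the places of bad reduction. There are $\F_2$-valued functions $f_{i,v}$ of a local quadratic character such that, for every quadratic character $\nu$ of $k$,
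\[\rk A_i(k)+\rk A_i^\nu(k)\equiv\sum_{v\in S}f_{i,v}(\nu_v)\pmod2.\]
They vanish on the trivial character, and $f_{i,v_j}$ takes the value $\delta_{ij}$ on the nontrivial unramified character.
\end{lemma}

\begin{proof}
Let $n_v$ be the dimension of the cokernel of the trace map to $A_i(k_v)$ from the quadratic algebra defined by $\nu_v$. By \cite[Theorem 10.12]{Morgan1},
\[\dim\Sel_2(A_i)+\dim\Sel_2(A_i^\nu)\equiv\sum_vn_v\pmod 2.\]
By (T1) the Cassels-Tate pairings of $A_i$ and $A_i^\nu$ are alternating \cite{PS}. So by (F) the left side has the parity of the sum of the ranks.

For $v\notin S$, the number $n_v$ is $0$ if $\nu_v$ is unramified and $\dim A_i(k_v)[2]$ otherwise. In both cases it is congruent to the Hilbert symbol $(\nu_v,\Delta_i)_v$, written additively. By reciprocity we may take $f_{i,v}=n_v+(\nu_v,\Delta_i)_v$.

Let $\nu_v$ be unramified and nontrivial, with $v=v_j$. If $j\neq i$, both terms vanish. If $j=i$, the geometric component group is cyclic of some order $c$, with Frobenius acting by $\pm1$. By Lang's theorem, $n_v=1$ if $c$ is even and $n_v=0$ if $c$ is odd. Inertia acts on $A_i[2]$ trivially if $c$ is even, and through a transvection if $c$ is odd. So exactly one of the two terms is nonzero.
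\end{proof}

Assume now that $k'=k$ or $k'\not\subseteq k(M)$, and put $H=G_{k'(M)}$. Let $q$ be a prime of good reduction which splits completely in $k'(\mu_\ell)$. Call $q$ \textbf{silent} if Frobenius fixes no nonzero vector of $M$. Say that $q$ has \textbf{type $i$} if its fixed space is a line in $M_i$.

At a silent prime, $H^1(k_q,M)=0$. At a prime of type $i$, the group $H^1(k_q,M)=H^1(k_q,M_i)$ is a plane, and the unramified classes form a line in it.

Both kinds of Frobenius elements exist by (T3). For odd $\ell$, use $-1$, and the sum of $-1$ with a transvection of a hyperbolic plane. For $\ell=2$, use cycles of lengths $2g_i+1$ and $2g_i$.

\begin{lemma}\label{cheb}
Let $N$ run over the $M_i$, together with the $M_i\otimes\Phi$ if $k'\neq k$. Let $V_N\subseteq H^1(k,N)$ be finite subspaces.
\begin{itemize}
\item[(a)] The evaluation map $H\to\prod_N\Hom(V_N,N)$ is surjective.
\item[(b)] Fix $i$, and a linear form on $V_N$ for each $N$ with index $i$. There are infinitely many primes of type $i$ at which the localization maps on these $V_N$ have the same kernels as the given forms.
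\end{itemize}
\end{lemma}

\begin{proof}
The modules $N$ are absolutely simple and pairwise nonisomorphic. Moreover $H^1(G_k/H,N)=0$. For odd $\ell$ this holds because $-1$ is central. For $\ell=2$ it follows from $\F_2^{2g_i+1}=M_i\oplus\F_2$, Shapiro's lemma and inflation-restriction. Thus $V_N$ embeds in $\Hom_{G_k}(H,N)$, and (a) follows.

If $q$ has Frobenius $hg$ with $h\in H$, an unramified class $t$ localizes to $t(h)+t(g)$ in $N/(g-1)N$. So (b) follows from (a) and Chebotarev's theorem.
\end{proof}

\subsection{The first descent}
We begin the proof of Theorem \ref{split}. Enlarge $S$ to contain the places above $2\ell\infty$, the places of bad reduction, and the places where $s$ ramifies. At the new places take splittings over $k_v^\ell$. For unmarked $v\in S$, let $\chi_v$ be the character defined by $F_v$ and $\sigma$.

If $\ell$ is odd, choose $k'$ split at the unmarked places of $S$, inert at the marked ones, and ramified at some place outside $S$. Then $k'\not\subseteq k(M)$, and every $\rk A_i(k')$ is odd by Lemma \ref{parity}. Let $\Sigma$ consist of $S$ and the places ramified in $k'$. Put $\chi_v=0$ at the places of $\Sigma$ not split in $k'$.

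If $\ell=2$, put $\Sigma=S$. Using Lemma \ref{parity}, choose each $\chi_{v_i}$ trivial or unramified so that, for every global $\chi$ with the components $(\chi_v)_{v\in S}$, every $A_i^\chi$ has odd rank.

In both cases $s_i\in\Sel_i^+$, by (L2).

\medskip\noindent\emph{Step 1: shrinking the Selmer groups.}
Add to $\Sigma$ a prime $q$ of type $i$, with any ramified $\chi_q$. This does not affect the Selmer groups with index $j\neq i$. By Poitou-Tate duality, the classes satisfying the conditions defining $\Sel_i^\pm$ away from $q$ map onto a line in the local cohomology at $q$. So by (L3) there are two cases. If localization at $q$ is nonzero on $\Sel_i^\pm$, the new group is its kernel. Otherwise the new group contains the old one with codimension at most one. We always use Lemma \ref{cheb}(b) to arrange that $s_q=0$.

For $\ell=2$, repeating this gives $\Sel_i^+=\langle s_i\rangle$.

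For odd $\ell$, put $d^\pm=\dim\Sel_i^\pm$. When self-dual local conditions $L_v$ are changed to $L_v'$, the Selmer dimension changes by $\sum_v\dim L_v/(L_v\cap L_v')$ modulo $2$ \cite[Theorem 1.4]{MR}. Our $\chi_v$ are nonzero only at places split in $k'$, where $L_v^+=L_v^-$. Comparing with the family $\chi_v=0$, and using (F), we get
\[d^++d^-\equiv\rk A_i(k')\equiv1\pmod2\]
at every stage. If $d^+>1$ and $d^->0$, one prime lowers both dimensions. If $(d^+,d^-)=(1,d)$ with $d\geq2$, lowering $d^-$ leads by parity to $(2,d-1)$. If $(d^+,d^-)=(d,0)$ with $d\geq3$, lowering $d^+$ leads to $(d-1,1)$. So we reach
\begin{equation}\label{small}
\Sel_i^+=\langle s_i\rangle\quad\text{and, if $\ell$ is odd,}\quad\Sel_i^-=0\qquad(1\leq i\leq r).
\end{equation}

\medskip\noindent\emph{Step 2: a global twist.}
Fix $g_0\in G_{k'(\mu_\ell)}$ with no nonzero fixed vector in $M$. Let $U$ be the finite group of classes in $H^1(k,\mu_\ell\otimes\Phi)$ unramified outside $\Sigma$. Choose a finite set $Q$ of silent primes outside $\Sigma$ whose Frobenius elements represent all of $g_0H$, modulo the subgroup of $H$ on which $U$ vanishes.

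A class $u\in U$ which is trivial at $Q$ vanishes on $H$, so it comes from $G_k/H$. If $\ell$ is odd, then $u=0$, since the central element of $G_k/H$ which generates $\Gal(k'(M)/k(M))$ acts on $\mu_\ell\otimes\Phi$ by $-1$. If $\ell=2$, then $u$ is a combination of the $\Delta_i$.

By Poitou-Tate duality, there is therefore a class $\chi\in H^1(k,\Phi)$ with the prescribed components at $\Sigma$, unramified outside $\Sigma\cup Q$, provided that for $\ell=2$ we have
\[\sum_{v\in\Sigma}(\chi_v,\Delta_i)_v=0\qquad(1\leq i\leq r).\]
If this fails for some $i$, then before choosing $Q$ we add one more prime of type $i$ with $s_q=0$. This changes only the $i$th sum, and leaves $\dim\Sel_i^+\leq2$.

Since the primes of $Q$ are silent, the $\Sel_i^\pm$ are the Selmer groups of the isogenies attached to $\chi$. For $\ell=2$ they have odd dimension, by our choice of the $\chi_{v_i}$. So \eqref{small} holds in all cases.

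\medskip\noindent\emph{Step 3: \eqref{small} implies that \eqref{y} has a solution.}
We must show that $s$ maps to zero in $\Sha(B_1/k)$, and we may treat one factor at a time. If $\ell=2$, then $\Sha(B_1/k)[2]$ has dimension at most one. Its dimension is even, since the Cassels-Tate pairing is alternating, so it is zero.

Let $\ell$ be odd. Over $k'$ the isogeny $\varphi$ has the same kernel as $\lambda$, and its Selmer group is $\Sel_i^+\oplus\Sel_i^-$, of dimension one. It suffices to show that $\Sha(B_1/k')[\lambda]$ has even dimension. For then it is zero, and the image of $s$ in $\Sha(B_1/k)$ is killed by both $2$ and $\ell$.

We recall the argument of \cite{MR}. Let $\theta:B_1\to B_0=B_1^\vee$ be the inverse of the $k'$-isomorphism $\mu$. The Rosati involution sends $\mu$ to $-\mu$, so $\theta^\vee=-\theta$. The Cassels-Tate pairing is skew-symmetric \cite{Flach}. Composing it with $\theta$ therefore gives a perfect symmetric pairing on $\Sha(B_1/k')$, with $\langle\rho b,b'\rangle=\langle b,\bar\rho b'\rangle$ for $\rho\in R$.

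The generator $\tau$ of $\Gal(k'/k)$ acts semilinearly and anticommutes with $\theta$. So the pairing $\langle b,\tau b'\rangle$ is perfect, skew-symmetric and $R$-balanced. Hence the $\ell$-primary part of $\Sha(B_1/k')$ is a direct sum of two isomorphic $R$-modules, as required.

\subsection{The second descent}
We now have a solution $y$ of \eqref{y}, and it remains to adjust its local position. Let $S'$ be the set of places of $S$ split in $k'$. For $v\in S'$, let $y_v$ be the local solution corresponding to $x_v$. Then $y-y_v\in B_1(k_v)$, and we want it to lie in $\lambda B_1(k_v)$. Put
\[V=\bigoplus_{v\in S'}B_1(k_v)/\lambda B_1(k_v)=\bigoplus_{v\in S'}L_v^-.\]
Let $V_0$ be spanned by the image of $\Sel^-=\bigoplus\Sel_i^-$ and by the classes $s_v$, each placed in its own summand.

It is enough to arrange that $(y-y_v)_v\in V_0$. Indeed, replacing $y_v$ by $\zeta y_v$ changes its class by $s_v$, and only alters the isomorphism $F\otimes k_v\cong F_v$. Also, $\Sel^-$ is nonzero only if $\ell=2$, and then it comes from $B_1(k)$, by which we may translate $y$. We will show that, by changing $\chi$, we can add any element of $V/V_0$ to the class of $(y-y_v)_v$.

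Let $\mathcal T$ be the finite group of classes $t\in H^1(k,M\otimes\Phi)$ such that $t_v\in L_v^-$ for $v\notin S'$, and $s_v\cup t_v=0$ for $v\in S'$. By Poitou-Tate duality, the linear forms on $V/V_0$ are exactly the forms
\[\langle e,t\rangle=\sum_{v\in S'}\inv_v(e_v\cup t_v),\qquad t\in\mathcal T.\]
Represent each $t$ by the unique cocycle with $t(g_0)=0$.

The class $s\cup t\in H^2(k,\mu_\ell\otimes\Phi)$ is everywhere locally trivial. At split places outside $S'$ this follows from (L1), and at nonsplit places the local group is zero. Since the global group embeds in $\Br(k')$, there is a $1$-cochain $\gamma_t$ with $d\gamma_t=s\cup t$. Enlarge $\Sigma$ so that $\chi$ and all the cochains $t$ and $\gamma_t$ factor through the maximal extension unramified outside $\Sigma$.

Let $\mathcal Q$ be the set of primes $q\notin\Sigma$ having a Frobenius element in $g_0H$ at which all $t\in\mathcal T$ vanish. These primes are silent. For $q\in\mathcal Q$, every $t$ vanishes on the corresponding decomposition group, so $\gamma_t$ restricts to an unramified character of that group.

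Let $\Psi$ be the group of classes in $H^1(k,\Phi)$ which are trivial at $\Sigma$ and unramified outside $\mathcal Q$. Let $\psi$ be a cocycle representing a nonzero element of $\Psi$. Then $\chi+\psi$ has the same local conditions as $\chi$. By Step 3, \eqref{y} has a solution $y_\psi$ for the twist by $\chi+\psi$. We claim that
\begin{equation}\label{var}
\langle y_\psi-y,\,t\rangle=\sum_{q\in\mathcal Q}\inv_q(\psi\cup\gamma_t)\qquad(t\in\mathcal T).
\end{equation}

The groups $B_m(\bar k)$ do not depend on the twist. Passing from $\chi$ to $\chi+\psi$ multiplies the action of $g$ by $\zeta^{\psi(g)}$. Lift $y$ and $y_\psi$ to points $y'$ and $y'_\psi$ of $B_2(\bar k)$, and put
\[\varepsilon(g)=\bigl(\zeta^{\psi(g)}gy'_\psi-y'_\psi\bigr)-\bigl(gy'-y'\bigr).\]
Both brackets lift $s(g)$, so $\varepsilon$ takes values in $\ker(B_2\to B_1)=M\otimes\Phi$. Each bracket is a cocycle for its own action. Since $\zeta^{j}\equiv1+j\lambda\pmod{\lambda^2}$, this gives $d\varepsilon=-\psi\cup s$. Therefore
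\[\omega=\varepsilon\cup t-\psi\cup\gamma_t\]
is a $2$-cocycle with values in $\mu_\ell$, and its local invariants sum to zero. We compute them.

For $v\in\Sigma$, there is a decomposition group on which $\psi$ vanishes identically. Any one will do if $v$ splits in $k'$. Otherwise use the fact that the affine action defined by $\psi$ is transitive, and conjugate the decomposition group so that it fixes $0$. On this group $\varepsilon$ is the Kummer cocycle of $y_\psi-y\in B_1(k_v)$. So the invariant is $\inv_v((y_\psi-y)\cup t_v)$, which is zero for $v\notin S'$ by (L1).

For $q\in\mathcal Q$, the invariant is $-\inv_q(\psi\cup\gamma_t)$, since $t$ vanishes there. At any other place all four cochains factor through the unramified quotient of the decomposition group, and the invariant is zero. This proves \eqref{var}.

By \eqref{var}, the map $\psi\mapsto y_\psi-y$ defines a homomorphism $\Psi\to V/V_0$. Suppose that it is not surjective, and let $t\in\mathcal T$ define a nonzero form vanishing on its image. Then $t\notin\Sel^-$.

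By \eqref{small} and Lemma \ref{cheb}(a), there is $h\in H$ with $s(h)=0$ and $t(h)\neq0$. As $a$ is nondegenerate, there is also $g\in H$ such that $s(g)$ and $t(h)$ have nontrivial Weil pairing. Let $c=(hg)^{-1}gh$. The equation $d\gamma_t=s\cup t$ gives
\[\gamma_t(c)=\gamma_t(gh)-\gamma_t(hg)\neq0,\qquad\gamma_t(g_0c)=\gamma_t(g_0)+\gamma_t(c).\]

Choose $q,q'\in\mathcal Q$ with Frobenius elements $g_0$ and $g_0c$ in a sufficiently large finite Galois extension. By \eqref{var}, the restrictions of $\gamma_t$ at $q$ and $q'$ annihilate every $\psi\in\Psi$ unramified outside $\{q,q'\}$. By Poitou-Tate duality, they are the localizations of a class $u\in H^1(k,\mu_\ell\otimes\Phi)$ unramified outside $\Sigma\cup\{q,q'\}$.

This $u$ is also unramified at $q$ and $q'$. So it lies in a finite group known before $q$ and $q'$ were chosen, and we may assume that it factors through our Galois extension. But $u$ restricts to a homomorphism on $H$, so $u(g_0c)=u(g_0)$. This contradicts $\gamma_t(c)\neq0$, and Theorem \ref{split} is proved. \qed

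\subsection{The proof of Theorem \ref{index}(c)}
We use induction on $P$. Let $\ell\mid P$ and $X'=X^{(P/\ell)}$, and choose $a\in X'^{(\ell)}(k)$. The factors of $X'$ with $s_i=0$ are trivial. Discard them, so that $a$ is nondegenerate.

Put all the original $v_i$ in $S$, and choose splittings over $k_v^\ell$ at the unmarked places. If $\ell=2$, the second splitting at a marked place exists, because the unramified trace map is surjective when the component group has odd order. Add to $S$ a place $v\nmid P$ of good reduction at which all solutions of $\ell x_0=a$ are rational. There choose a diagonal splitting over a ramified cyclic extension.

Theorem \ref{split} gives a field $F$ of degree $\ell$, with dihedral or cyclic Galois closure, which splits $X'$. It is unramified at the $v_i$. It is totally ramified at $v$, hence linearly disjoint from $k(A[P])$. So the hypotheses persist over $F$, and $X_F$ has period dividing $P/\ell$. By induction $X$ has a point over a solvable tower of degree dividing $P$. This degree is a multiple of the period, so it equals $P$. \qed

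\section{On zero-cycles over local and global fields}

We will often use the fact that the class of a point in $\CH(X_v)/n$ is a locally constant function of the point \cite[Lemme 1.8]{Wit}. The trace map $\Res_{F/L}X\to X^{(\ell)}$ is smooth. So over a local field, a splitting of $a$ can be deformed to a splitting of any nearby point, with the same algebra and the same class modulo $n$.

\begin{lemma}\label{MB}
Let $V$ be a smooth geometrically integral $k$-variety. Suppose given finitely many places $u_j$ of $k$, not necessarily distinct, finite extensions $L_j/k_{u_j}$, and nonempty open sets $\Omega_j\subseteq V(L_j)$. Then there are an admissible extension $K$, distinct places $w_j\mid u_j$ with $K_{w_j}\cong L_j$, and a point of $V(K)$ lying in every $\Omega_j$. If $V(k)\neq\emptyset$ and $L_j=k_{u_j}$ for all $j$, we may also require a given finite set of places to split completely in $K$.
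\end{lemma}

\begin{proof}
Weak approximation and Hilbert irreducibility give an admissible field with the required completions. Over that field apply Moret-Bailly's theorem \cite{MB}, in the form \cite[Proposition 2.1]{HSBT}. It provides a point over an extension which is linearly disjoint from a given one and totally split at the given places, lying in the given open sets at all places above them.
\end{proof}

This lemma gives no control of the degree of $K$. The next result does, provided that there is no obstruction in the Chow group.

\begin{prop}\label{merge}
Let $\pi:X\to Y$ be a finite \'etale cover of degree $\delta$, where $Y$ is smooth, projective, geometrically integral and of positive dimension. Let $n\geq1$, let $y\in\CH(Y)$, and let $S$ be a finite set of places. Suppose that for each $v\in S$ we have
\[y\equiv\sum_jm_j\Tr_{L_j/k_v}[u_j]\pmod{n\delta\,\CH(Y_v)}\]
with $m_j\in\Z$ and $u_j\in Y(L_j)$, and fix a neighborhood $\Omega_j$ of each $u_j$. Then there are an admissible $K$ and a point $b\in Y(K)$ such that
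\[\Tr_{K/k}[b]-y\in n\,\pi_*\CH(X),\]
and such that the places $w$ above each $v\in S$ are partitioned as follows.
\begin{itemize}
\item[(i)] For each $j$ there is a positive number of places, congruent to $m_j$ modulo $n$, with $K_w\cong L_j$ and $b\in\Omega_j$.
\item[(ii)] The remaining places form a nonempty set. At each of them $b=\pi(x_w)$ with $x_w\in X(K_w)$, and $\sum_w\Tr[x_w]\in n\CH(X_v)$.
\end{itemize}
\end{prop}

\begin{proof}
Put $N=n\delta$ and $y_v=\sum m_j\Tr[u_j]$, and represent $y$ by a cycle.

\medskip\noindent\emph{Step 1: reduction to a curve.}
We construct a smooth projective geometrically integral curve $C\to Y$ and a divisor $D$ on $C$ mapping to the class $y$. After moving the $u_j$ within the $\Omega_j$, they will lift to $C$ in such a way that $D-y_v\in N\Pic(C_v)$ for all $v\in S$.

By Bertini's theorem, the function field of a curve is multiplicatively generated by functions with simple zeros and poles. So for $v\in S$ we have an equality of cycles on $Y_v$,
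\[y-y_v-Ne_v=f_v^{-1}(0)-f_v^{-1}(\infty).\]
Here $e_v$ is a zero-cycle, and $f_v:\Gamma_v\to\PP^1$ is finite and \'etale over $0$ and $\infty$, where $\Gamma_v$ is a smooth projective curve, possibly disconnected, mapping to $Y_v$. Algebraic points are dense in the $k_v$-points of a smooth variety defined over the algebraic closure of $k$ in $k_v$. So by spreading out and specializing, which moves the $u_j$ only slightly, we may assume that all these data are defined over a number field $k^{(v)}\subseteq k_v$ containing $k$.

Let $\mathcal P=\prod_{v\in S}\Res_{k^{(v)}/k}\PP^1$. The fibers of the $f_v$ form a finite flat family $(\mathcal B_t)_{t\in\mathcal P}$ mapping to $Y$. The image cycles $b_t$, for $t\in\mathcal P(k)$, are rationally equivalent to $b_0$. Let $t(v)\in\mathcal P(k_v)$ have coordinate $\infty$ on the factor given by the inclusion $k^{(v)}\subseteq k_v$, and coordinate $0$ on all other factors. Then $\mathcal B_{t(v)}$ is \'etale, and
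\begin{equation}\label{cyc}
y+b_{t(v)}-b_0=y_v+Ne_v
\end{equation}
as cycles. Let $Z\subseteq Y$ be a finite reduced $k$-subscheme containing all the $u_j$ and the supports of $y$, $b_0$, and all the $e_v$ and $b_{t(v)}$. Regard it as $Z\times\{0\}\subseteq Y\times\PP^1$.

Fix a large integer $d$, and let $\mathcal U$ parameterize the following triples.
\begin{itemize}
\item A point $t\in\mathcal P$ with $\mathcal B_t$ \'etale.
\item A nowhere zero function $\vartheta$ on $\mathcal B_t$ separating its geometric points. This embeds $\mathcal B_t$ in $Y\times\PP^1$, away from $Z$.
\item A tuple of $\dim Y$ sections of $\mathcal O(d)$ on $Y\times\PP^1$, vanishing on $Z\cup\mathcal B_t$ and cutting out a smooth curve $C$.
\end{itemize}
The variety $\mathcal U$ is open in a tower of vector bundles over an open subset of $\mathcal P$, so it satisfies weak approximation. Each curve $C$ carries the divisor $D=y+\mathcal B_t-b_0$.

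In a smooth proper family of curves with a line bundle, divisibility of the bundle by $N$ is an open condition on the $k_v$-points of the base. Indeed, it is the vanishing of a class in $H^2(C,\mu_N)$, which spreads to an \'etale neighborhood by proper base change. So it suffices to find, for each $v\in S$, one point of $\mathcal U(k_v)$ at which $D-y_v\in N\Pic(C)$.

Take $t=t(v)$ and $\vartheta=c\vartheta_0$, and let $c\to0$. The schemes $Z\cup\mathcal B_t$ form a flat family of divisors in $Z\times\mathbb A^1$, whose limit has embedding dimension at most one. For large $d$ the limit lies on a smooth complete intersection curve \cite{AK}, whose equations extend to nearby $c$. At $c=0$ the divisor $D-y_v$ equals $Ne_v$, by \eqref{cyc}. By openness, any small $c\neq0$ will do.

\medskip\noindent\emph{Step 2: moving on the curve.}
Choose positive integers $m_j'\equiv m_j\pmod N$ and a closed point $h$ of $C$. For large $m$ and each $v\in S$, we have
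\[D+mNh\sim\sum_jm_j'\Tr[u_j]+ND_v\]
on $C_v$, with $D_v$ reduced, effective and of large degree. Let $E_v$ be the \'etale algebra made of $m_j'$ copies of each $L_j$ and $n$ copies of the algebra of $D_v\times_YX$. The right side is the divisor of a point $p_v\in C(E_v)$.

The support of $p_v$ has more than $2g(C)$ geometric points. So the map from $\Res_{E_v/k_v}C$ to the Picard scheme is smooth at $p_v$, even after any two geometric coordinates are frozen. We can therefore move $p_v$ slightly within its fiber, so that it becomes a reduced divisor in $|D+mNh|$.

By Hilbert's irreducibility theorem with weak approximation \cite{Ek}, this linear system contains a closed point with admissible residue field $K$ which is close to each $p_v$. Then $K\otimes k_v\cong E_v$, and the image $b\in Y(K)$ satisfies (i) and (ii). Finally, $\Tr[b]-y=mNh=mn\,\pi_*\pi^*h$ in $\CH(Y)$.
\end{proof}

Addition on $A$ makes $\CH(A)$ a ring. The following integral statement is related to Bloch's nilpotence theorem \cite{Bloch}; we include a proof.

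\begin{lemma}\label{nil}
Let $L\supseteq k$ be a field and $\gamma\in A(L)$. Then $[\gamma]-[0]$ is nilpotent in $\CH(A_L)$.
\end{lemma}

\begin{proof}
Choose a smooth projective geometrically integral curve $C\subseteq A_L$ through $o=0$ and $p=\gamma$, and let $m\geq2g(C)$. The map $\Sym^{m-1}C\to\Sym^mC$ which adds $o$ is surjective on $\CH$, since both varieties are projective bundles over the Jacobian.

Let $\Pi_j$ be the correspondence on $\Sym^mC$ which replaces $j$ of the $m$ points by $o$ in all possible ways. Put $\Pi=\sum_j(-1)^j\Pi_j$. It sends the point $p_1+\dots+p_m$ to the product $\prod_i([p_i]-[o])$. So it kills every point containing $o$, and hence it is zero on $\CH$. Apply this to the point $mp$, and push forward to $A$.
\end{proof}

\section{The proof of Theorem \ref{LG}}

In this section all Chow groups are tensored with $\Z_{(\ell)}$, and $n$ is a power of $\ell$. We may always enlarge $S$, and we assume that it contains the marked places. Let $J(X_v)\subseteq T(X_v)$ be generated by the traces $\Tr_{L/k_v}\xi$, where $L/k_v$ is finite and $\xi$ is a combination of $L$-rational points with $\alb\xi=0$.

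\begin{cor}\label{modJ}
Let $a\in X^{(\ell)}(k)$ be nondegenerate, and let $S$ contain the places where $X$ has no point. Suppose given a cyclic splitting $x_v$ of $a$ for each $v\in S$, diagonal at the marked places. Then there is $z\in\CH(X)$ with $\alb z=a$ and $z-[x_v]\in J(X_v)$ for all $v\in S$.
\end{cor}

\begin{proof}
Apply Theorem \ref{split}, using the given diagonal point for both splittings at a marked place if $\ell=2$. Take $z=[x]$. If $F\otimes k_v$ is split, the assertion at $v$ is clear. At a marked place with $\ell$ odd, the same argument works over $k'\otimes k_v$, and we divide by $2$.

Otherwise $F_v$ is a cyclic field extension and $x=x_v+\sigma c-c$. Put $\xi=[x_v+c]-[x_v]$, computed over $F_v$. The cycle $[x]-[x_v]+\xi-\sigma\xi$ on $X_{F_v}$ consists of rational points and has Albanese image zero. Its trace is the required difference.
\end{proof}

\subsection{Removing the error term}

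\begin{prop}\label{J}
The image of $T(X)$ in $\prod_{v\in S}\CH(X_v)/n$ contains the image of $\prod_{v\in S}J(X_v)$.
\end{prop}

For a local field $L$, let $\fa_L$ be the augmentation ideal of $\Z[A(L)]$, and write $\fa_v$ for $\fa_{k_v}$. We use the same letters for the images in $\CH$. The symbol
\[\{\alpha,\beta\}=([\alpha]-[0])([\beta]-[0])\]
is symmetric, and it is bilinear modulo $\fa_L^3$. Let $J_m(v)$ be generated by the traces of the $\fa_L^m$, for $L/k_v$ finite. Thus $J(A_v)=J_2(v)$.

\begin{lemma}\label{symbol}
Let $w\in S$ be unmarked, and let $\xi\in\fa_w^2$. There is $z\in T(A)$ whose localization lies in
\begin{itemize}
\item $\xi+\ell\fa_w^2+\fa_w^3$ at $w$;
\item $\ell\fa_v^2+\fa_v^3$ at the other unmarked $v\in S$;
\item $\ell J_2(v)+J_3(v)$ at the marked places.
\end{itemize}
\end{lemma}

\begin{proof}
Add to $S$ the places above $\ell\infty$ and the places of bad reduction. Let $v_*\notin S$ be a finite place at which $M$ is rational, and choose $\alpha_*\in A(k_{v_*})$ with no component divisible by $\ell$. We will use $v_*$ only to ensure nondegeneracy.

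\medskip\noindent\emph{The case $\ell=2$.}
We may assume that $\xi=\{\beta,\gamma\}$. Lemma \ref{MB} gives an admissible $K$, totally split at $S$, and a point $a\in A(K)$ with three properties. It is close to $\beta+\gamma$ at one place above $w$, it lies in $4A(K_v)$ at one place above each $v_i$, and it is close to $\alpha_*$ at a place above $v_*$. Since we can take the trace at the end, we may assume that $K=k$.

Apply Theorem \ref{split} to $X=A$. Use the splitting $(\beta,a-\beta)$ at $w$, and $(0,a)$ at the other unmarked places. At a marked place use the diagonal splittings given by a point $x_0\in2A(k_v)$ with $2x_0=a$. Put $z=[a]+[0]-[x]$.

At an unmarked place, $x=(b,a-b)$, where $b$ has the prescribed value modulo $2A(k_v)$. So $z=\{b,a-b\}$ has the required form.

At a marked place, $x=x_0+2c$ with $\sigma c=-c$. Write $e_c=[c]-[0]$, computed over $F_v$. Then $e_{2c}=2e_c+e_c^2$, $\ e_c+e_{-c}=-e_ce_{-c}$, and $\Tr e_c=\Tr e_{-c}$. Hence
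\[\Tr e_{2c}=\Tr(e_c^2-e_ce_{-c})\equiv2\Tr e_c^2\pmod{J_3(v)}.\]
It follows that $z=\{x_0,x_0\}-[x_0]\cdot\Tr e_{2c}$ lies in $2J_2(v)+J_3(v)$.

\medskip\noindent\emph{The case of odd $\ell$.}
By polarization we may assume that $\xi=2\{\alpha,\alpha\}$. Put $\alpha_w=\alpha$, $\alpha_{v_*}=\alpha_*$, and $\alpha_v=0$ for the other $v\in S$. Let $S_*=S\cup\{v_*\}$. We first find $s\in H^1(k,M)$ equal to the Kummer class of $\alpha_v$ at each $v\in S_*$.

Pairing with the $\alpha_v$ gives a linear form on the classes of $H^1(k,M_i)$ unramified outside $S_*$. By Lemma \ref{cheb}(b) with $k'=k$, choose a prime $q_i\notin S_*$ of type $i$ at which localization has the same kernel as this form. By Poitou-Tate duality there is a class $s_i$ with the required localizations, unramified outside $S_*\cup\{q_i\}$.

By reciprocity, $s_i$ is isotropic at $q_i$. The plane $H^1(k_{q_i},M)$ has just two isotropic lines, namely the unramified line and the line $L_{q_i}^+$ of a ramified character. So if $(X,a)$ is the pair with class $s$, then $a$ has a cyclic splitting at every place, by (L2). Moreover $a$ is nondegenerate.

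For $v\in S$, identify $X_v$ with $A_v$ so that $a=\alpha_v$. Apply Theorem \ref{split} with splittings over $k_v^\ell$ at the unmarked places of $S$. We obtain a cyclic $k'$-algebra $F'=F\otimes k'$ and a point $x\in X(F')$. Define
\[p=(\sigma^{-1}-1)x,\qquad p'=(\sigma-1)^{\ell-2}x,\qquad z=\Tr_{F'/k}\{p,p'\}.\]
Here $p,p'\in A(F')$, so $z\in T(A)$.

The algebra $F'$ splits at each place of $k'$ above $v\in S$. There $x=(x_j)_{j\in\F_\ell}$ with $\sum x_j=\alpha_v$. Since $(\sigma-1)^{\ell-1}\equiv1+\sigma+\dots+\sigma^{\ell-1}\pmod\ell$, we have
\[\sum_jp_j\otimes p_j'=\sum_jx_j\otimes\bigl((\sigma-1)^{\ell-1}x\bigr)_j\equiv\alpha_v\otimes\alpha_v\pmod\ell.\]
An unmarked place has two places of $k'$ above it, and $\alpha_v=0$ at a marked place. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{J}]
First let $X=A$. Let $\mathcal N$ be the image of $T(A)$, and let $\mathcal I_m$ be the image of $\prod_{v\in S}\fa_v^m$. The map $A(k_v)\to\CH(A_v)/n$ factors through a finite quotient of $A(k_v)$. So $\mathcal I_m=0$ for large $m$, by Lemma \ref{nil}. We claim that
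\begin{equation}\label{nak}
\mathcal I_m\subseteq\mathcal N+\ell\mathcal I_m+\mathcal I_{m+1}\qquad(m\geq3).
\end{equation}

Consider a generator $\prod_{j=1}^m([\alpha_j]-[0])$ at a place $v\in S$. By Lemma \ref{MB}, there are an admissible $K$, totally split at $S$, and points $c_3,\dots,c_m\in A(K)$ as follows. They are close to $\alpha_3,\dots,\alpha_m$ at a place $w\mid v$. They are close to $0$ at one place above each $v_i$, different from $w$, which we mark.

Apply Lemma \ref{symbol} over $K$ to $\xi=\{\alpha_1,\alpha_2\}$ at $w$. Multiply the resulting cycle by $\prod_{j\geq3}([c_j]-[0])$. The product vanishes modulo $n$ at the marked places. At the other places above $S$ it has the value required by \eqref{nak}. Taking the trace to $k$ proves the claim.

It follows from \eqref{nak} that $\mathcal I_3\subseteq\mathcal N$. Every finite extension $L/k_v$ is a completion of an admissible field. Applying this inclusion over such fields and taking traces, we find that $\mathcal N$ contains the image of $\prod J_3(v)$.

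In the same way, apply Lemma \ref{symbol} over an admissible field having $L$ as its completion at an unmarked place. This shows that the image of $\prod J_2(v)$ lies in $\mathcal N$ plus $\ell$ times itself. As $n$ is a power of $\ell$, it lies in $\mathcal N$.

For general $X$, a generator of $J(X_v)$ comes from a field $L$ with $X(L)\neq\emptyset$. By Lemma \ref{MB}, $L$ is a completion of an admissible field over which $X\cong A$. Apply the case already proved over that field, and take the trace.
\end{proof}

\subsection{Induction on the period}
We need one local observation. Given $z_v\in\CH(X_v)$, choose a Galois extension of $k_v$ containing the residue fields of a representing cycle. Let $E$ be the fixed field of a Sylow $\ell$-subgroup. Then $z_v$ is the trace of its restriction to $E$, divided by $[E:k_v]$. Every residue field of the restricted cycle is a tower of cyclic extensions of degree $\ell$ over $E$. This has two consequences.
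\begin{itemize}
\item[(A)] If $\ell\mid\deg z_v$, then $z_v$ is a linear combination of traces of classes of cyclic splittings. (The $E$-rational points are grouped $\ell$ at a time.)
\item[(B)] Modulo $J(A_v)$, the group $T(A_v)$ is generated by traces of cycles
\[[x]-[\alpha]-(\ell-1)[0],\]
where $x$ is a cyclic splitting of a point $\alpha\in A(L)$.
\end{itemize}
Here and below we identify $A^{(\ell)}$ with $A$. We prove Theorem \ref{LG} by induction on the power of $\ell$ dividing $P$.

\medskip\noindent\emph{The case $\ell\nmid P$.}
The index is then prime to $\ell$. By Proposition \ref{merge}, with $\pi$ the identity and $S$ empty, $X$ has a point over an admissible field of degree prime to $\ell$. By restriction and trace we may assume that $X=A$. After subtracting a global cycle we may also assume that $a=0$.

By (B) and Proposition \ref{J}, it is enough to approximate modulo $J$ the trace of one cycle $[x]-[\alpha]-(\ell-1)[0]$ at one place, and zero at the other places of $S$. Lemma \ref{MB} gives an admissible $K$ and a point $b\in A(K)$ which is close to $\alpha$ at a place $w$ with $K_w=L$, and close to $0$ at marked places different from $w$. One more local condition makes $b$ nondegenerate.

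Apply Corollary \ref{modJ} to $b$. Use a deformation of $x$ at $w$, diagonal splittings at the marked places, and $(b,0,\dots,0)$ at the other places above $S$. If $z_K$ is the resulting cycle, then $\Tr_{K/k}\bigl(z_K-[b]-(\ell-1)[0]\bigr)$ is the required element of $T(A)$.

\medskip\noindent\emph{The case $\ell\mid P$.}
Put $Y=X^{(\ell)}$, which has period $P/\ell$. Let $\pi:X\to Y$ be multiplication by $\ell$, of degree $\delta=\ell^{2\dim A}$. The degree of $a$ is divisible by $\ell$, so $a\in Y^\bullet(k)_{(\ell)}$.

Add to $S$ a finite place $v_*$ at which $X$ has a point and $M$ is rational. By (A), for each $v\in S$ we can write
\[z_v=\sum_jm_j\Tr_{L_j/k_v}[x_j],\]
where $x_j$ is a cyclic splitting of a point $u_j\in Y(L_j)$. At $v_*$ we include, with coefficient zero, a splitting of a nondegenerate point.

The cycles $y_v=\sum m_j\Tr[u_j]$ on $Y_v$ have Albanese image $a$. By induction there is $y\in\CH(Y)$ with $\alb y=a$ and $y\equiv y_v\pmod{n\delta}$ for $v\in S$. After multiplying everything by an integer prime to $\ell$, we may assume that $y$ and the $m_j$ are integral.

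Apply Proposition \ref{merge} with small neighborhoods $\Omega_j$. We get an admissible $K$ and a point $b\in Y(K)=X^{(\ell)}(K)$, with
\[\Tr_{K/k}[b]=y+n\,\pi_*\xi,\qquad\xi\in\CH(X).\]
The point $b$ is nondegenerate, because it is so at a place above $v_*$.

At the places in (i) of Proposition \ref{merge}, deform $x_j$ to a splitting of $b$. At the places in (ii), take the diagonal splitting $x_w$. Mark one place of the second kind above each $v_i$. For each $v\in S$, the traces of the classes of these splittings add up to $z_v$ modulo $n$.

Corollary \ref{modJ} over $K$ now gives $z_K\in\CH(X_K)$ with $\alb z_K=b$. Put
\[z=\Tr_{K/k}z_K-n\ell\,\xi.\]
Then $\alb z=a$, and $z-z_v\in J(X_v)+n\CH(X_v)$ for every $v\in S$. By Proposition \ref{J} we can correct $z$ by an element of $T(X)$ so that $z\equiv z_v\pmod n$ for every $v\in S$. This completes the proof of Theorem \ref{LG}. \qed

\section{Concluding remarks}

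\noindent I. We have not removed (F). In the proof of Theorem \ref{LG} it is needed only for the $2$-primary and $\ell$-primary parts of $\Sha$. Thus a counterexample to Theorem \ref{LG} for an $\ell$-typical $A$ would exhibit an infinite Shafarevich-Tate group.

\medskip\noindent II. Let $A$ be any principally polarized abelian variety with $\operatorname{End}(A_{\bar k})=\Z$ and with a semistable place $v\nmid2$ of toric rank one. Condition (T1) holds over $k(A[2])$. By Hall's theorem \cite{Hall}, so does (T3), for all large $\ell$. The conclusion of Theorem \ref{LG} descends through extensions of degree prime to $\ell$. So under (F), Theorem \ref{index}(a) holds for every torsor under $A$ whose period is prime to a fixed integer depending only on $A$ and $k$.

\medskip\noindent III. At $\ell=2$ we have treated only the Galois group $S_{2g+1}$. For the group $\Sp_{2g}(\F_2)$ the Cassels-Tate pairing need not be alternating, and a further class lies in the Selmer group of every twist. Morgan \cite{Morgan2} overcomes this difficulty for Kummer varieties. It would be interesting to combine his argument with ours.

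\medskip\noindent IV. The conjecture remains open for arbitrary abelian varieties. Our proof of Theorem \ref{BM} uses only the Brauer classes coming from $H^1(k,A^\vee)$. When the Galois image is small, other classes must be taken into account, and Theorem \ref{LG} should not be expected to hold as stated. Also, the points we construct are forced by parity, which is the purpose of (T2). A different source of points seems to be needed for abelian varieties whose rank has even parity over every finite extension.

\begin{thebibliography}{99}

\bibitem{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).

\bibitem{AK} A. Altman and S. Kleiman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979).

\bibitem{Bloch} S. Bloch, \emph{Some elementary theorems about algebraic cycles on abelian varieties}, Invent. Math. 37 (1976).

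\bibitem{Cassels} J.W.S. Cassels, \emph{Arithmetic on curves of genus 1, IV}, J. Reine Angew. Math. 211 (1962).

\bibitem{CW} M. \c{C}iperiani and A. Wiles, \emph{Solvable points on genus one curves}, Duke Math. J. 142 (2008).

\bibitem{Clark1} P.L. Clark, \emph{The period-index problem in WC-groups I: elliptic curves}, J. Number Theory 114 (2005).

\bibitem{Clark2} P.L. Clark, \emph{The period-index problem in WC-groups II: abelian varieties}, arXiv:math/0406135.

\bibitem{CS} P.L. Clark and S. Sharif, \emph{Period, index and potential $\Sha$}, Algebra Number Theory 4 (2010).

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \emph{L'arithm\'etique du groupe de Chow des z\'ero-cycles}, J. Th\'eor. Nombres Bordeaux 7 (1995).

\bibitem{CTSS} J.-L. Colliot-Th\'el\`ene, F. Scavia and A. Skorobogatov, \emph{Zero-cycles on surfaces dominated by products of hyperelliptic curves}, arXiv:2607.18906.

\bibitem{Ek} T. Ekedahl, \emph{An effective version of Hilbert's irreducibility theorem}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990.

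\bibitem{Flach} M. Flach, \emph{A generalisation of the Cassels-Tate pairing}, J. Reine Angew. Math. 412 (1990).

\bibitem{GK} E. Gazaki and A. Koutsianas, \emph{Weak approximation for $0$-cycles on a product of elliptic curves}, arXiv:2112.15145.

\bibitem{Hall} C. Hall, \emph{An open-image theorem for a general class of abelian varieties}, Bull. Lond. Math. Soc. 43 (2011).

\bibitem{Harpaz} Y. Harpaz, \emph{Second descent and rational points on Kummer varieties}, Proc. Lond. Math. Soc. 118 (2019).

\bibitem{HS} Y. Harpaz and A. Skorobogatov, \emph{Hasse principle for Kummer varieties}, Algebra Number Theory 10 (2016).

\bibitem{HW} Y. Harpaz and O. Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. 183 (2016).

\bibitem{HSBT} M. Harris, N. Shepherd-Barron and R. Taylor, \emph{A family of Calabi-Yau varieties and potential automorphy}, Ann. of Math. 171 (2010).

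\bibitem{LSTX} A. Landesman, A. Swaminathan, J. Tao and Y. Xu, \emph{Surjectivity of Galois representations in rational families of abelian varieties}, Algebra Number Theory 13 (2019).

\bibitem{LT} S. Lang and J. Tate, \emph{Principal homogeneous spaces over abelian varieties}, Amer. J. Math. 80 (1958).

\bibitem{MR} B. Mazur and K. Rubin, \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. 166 (2007).

\bibitem{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem{Morgan1} A. Morgan, \emph{Quadratic twists of abelian varieties and disparity in Selmer ranks}, Algebra Number Theory 13 (2019).

\bibitem{Morgan2} A. Morgan, \emph{Hasse principle for Kummer varieties in the case of generic $2$-torsion}, arXiv:2309.02374.

\bibitem{ONeil} C. O'Neil, \emph{The period-index obstruction for elliptic curves}, J. Number Theory 95 (2002).

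\bibitem{PS} B. Poonen and M. Stoll, \emph{The Cassels-Tate pairing on polarized abelian varieties}, Ann. of Math. 150 (1999).

\bibitem{Saito} S. Saito, \emph{Some observations on motivic cohomology of arithmetic schemes}, Invent. Math. 98 (1989).

\bibitem{Sk} A. Skorobogatov, \emph{Torsors and rational points}, Cambridge University Press, 2001.

\bibitem{SSD} A. Skorobogatov and P. Swinnerton-Dyer, \emph{$2$-descent on elliptic curves and rational points on certain Kummer surfaces}, Adv. Math. 198 (2005).

\bibitem{Wills} M. Wills, \emph{On the local-to-global principle for zero-cycles on self products of elliptic curves with CM}, arXiv:2509.13641.

\bibitem{Wit} O. Wittenberg, \emph{Z\'ero-cycles sur les fibrations au-dessus d'une courbe de genre quelconque}, Duke Math. J. 161 (2012).

\end{thebibliography}

\end{document}
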